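\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\STop}{\mathrm{STop}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Lk}{\mathrm{Lk}}
\newcommand{\lk}{\mathrm{lk}}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
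\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Topological Pontryagin classes at odd primes]{Algebraic independence of\\topological Pontryagin classes at odd primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $G/\Top(d)\to G/\Top$ has a section after completion at any odd prime, as soon as $d\geq5$. It follows that Sullivan's $\bZ[\frac12]$-integral forms of the topological Pontryagin classes are algebraically independent on $G/\Top(d)$ modulo every odd prime.
\end{abstract}
\maketitle

\section{Statement}

A $d$-dimensional vector bundle has $p_i=0$ for $2i>d$. Rational Pontryagin classes also exist on the space $B\Top(d)$, which classifies fibre bundles with fibre $\bR^d$, and Weiss \cite{WeissP} discovered that this vanishing fails there. Galatius and Randal-Williams \cite{GRW} then proved that
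\begin{equation}\label{eq:GRW}
\bQ[e^2,p_1,p_2,\ldots]\lra H^*(B\Top(2n);\bQ)
\end{equation}
is injective for $2n\geq6$, and gave a version in rationalised integral cohomology for all $d\geq4$. Krannich and Kupers \cite{KK} have since shown that $B\Top(d)\to B\Top$ has a rational section after taking loop spaces, for $d\geq6$. As they point out, neither of these two results implies the other. Our purpose is to construct a section before taking loop spaces, and to do so at every odd prime.

The appropriate setting is the space $G/\Top$ classifying stable topological bundles with a fibre homotopy trivialisation. It is rationally equivalent to $B\Top$, and Sullivan's equivalence $G/\Top[\frac12]\simeq B\SO[\frac12]$ (see \cite[Chapter 4]{MM}) gives
$$H^*(G/\Top;\bZ[\tfrac12])=\bZ[\tfrac12][\wp_1,\wp_2,\ldots],$$
where $\wp_i$ is a non-zero rational multiple of $p_i$ modulo decomposables. Let $G/\Top(d)$ be the homotopy fibre of $B\Top(d)\to BG$. We write $Z^\wedge_p$ for Sullivan's $p$-profinite completion of a space $Z$, which is the usual $p$-completion if $Z$ is simply connected and of finite type.

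\begin{theorem}\label{thm:section}
For $d\geq5$ and every odd prime $p$, the map
$$(G/\Top(d))^\wedge_p\lra(G/\Top)^\wedge_p$$
has a section.
\end{theorem}

Every mod $p$ cohomology class of $Z$ extends naturally over $Z^\wedge_p$, so we obtain:

\begin{corollary}\label{cor:indep}
For $d\geq5$ and every odd prime $p$, the map
$$\bF_p[\wp_1,\wp_2,\ldots]\lra H^*(G/\Top(d);\bF_p)$$
is injective.
\end{corollary}

The space $G/\Top(6)$ has finite type by \cite{Kupers}. For $d\geq6$ the theorem therefore shows that $G/\Top(d)\to G/\Top$ is surjective on both homology and homotopy groups after inverting 2. Rationalising, we recover the independence of the $p_i$ from \cite{GRW} and the looped section of \cite{KK}.

There are consequences for $B\Top(d)$ itself. Let $\Delta$ be the Sullivan orientation, and let $q_i\in H^{4i}(B\Top;\bZ[\frac12])$ be the Pontryagin classes of the $KO[\frac12]$-theory class $\psi^2(\Delta)/\Delta$. Rationally these are another set of polynomial generators of $\bQ[p_1,p_2,\ldots]$.

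\begin{corollary}\label{cor:BTop}
For $d\geq5$ and $p$ odd, the classes $q_i$ with $p\nmid 4^i-1$ are algebraically independent in $H^*(B\Top(d);\bF_p)$. For $p\geq5$ this ring thus contains a polynomial ring on infinitely many generators.
\end{corollary}

The fibre homotopy trivialisation can be destabilised too. Write $G(d)$ for the monoid of homotopy automorphisms of $S^{d-1}$.

\begin{corollary}\label{cor:unstable}
For $d\geq6$ and $p$ odd, $(G(d)/\Top(d))^\wedge_p\to(G/\Top)^\wedge_p$ has a section.
\end{corollary}

A simpler form of the argument handles the Euler class. The Hirzebruch classes have preferred lifts $\cL_i\in H^{4i}(B\Top;\bZ[\frac1{(2i+1)!}])$, see \cite[Section 2.1]{GRW}, and \eqref{eq:GRW} remains injective at every prime where these can be reduced:

\begin{theorem}\label{thm:Euler}
For $2n\geq6$ and every odd prime $p>2m+1$, the map
$$\bF_p[e,\cL_1,\ldots,\cL_m]\lra H^*(B\STop(2n);\bF_p)$$
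is injective.
\end{theorem}

\begin{remark}
In \cite{GRW} each polynomial is detected on $BC_p$ for primes which are large in terms of that polynomial. At a fixed prime such maps cannot prove algebraic independence, since any two classes $x,y\in H^{2r}(BC_p;\bF_p)$ satisfy $x^py=xy^p$.
\end{remark}

\subsection{Strategy}
Suppose that a bundle of closed 5-manifolds has a fibrewise degree one normal map to the torus $T^5$. Its vertical tangent bundle has rank 5, and the stable class of this bundle is determined by the family of surgery kernels. We would therefore like to realise a prescribed local system of kernels by a fibre bundle.

To do so we tensor the local system with a form of signature 4 which is free over the group ring of $\Gamma=(C_p)^N$, and let $N$ tend to infinity. We then show that
\begin{enumerate}[(i)]
\item the space of realisations has the equivariant cohomology of a point once the Chern classes of $\Gamma$ are inverted;
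\item maps into $p$-profinite completions descend along such equivalences.
\end{enumerate}
The reason for (i) is that realisations can be described by links whose components are permuted freely by $\Gamma$. By the multiple disjunction theorem of Goodwillie and Klein \cite{GK}, a cohomology class of given degree on the space of links involves only boundedly many components at a time.

The use of handle attachments with prescribed multisignature comes from \cite{GRW}, and the passage to finite covers of the torus from Kirby's torus trick. The filtration used for (i) is borrowed from Goodwillie--Weiss calculus. Step (ii) is inspired by the unstable localisation theorem of Dwyer and Wilkerson \cite{DW} and by Mandell's work on cochains \cite{Mandell}.

\subsection{The prime 2 and low dimensions}
Theorem \ref{thm:section} is false at $p=2$ for every $d$. Indeed, we may increase $d$ until \cite{Kupers} applies, and a section would then lift an odd multiple of the generator of $\pi_{4k}(G/\Top)$ for every $k$. An odd multiple of the Milnor sphere would thus come from $\pi_{4k-1}(\Top(d)/\OO(d))$. For large $k$ this contradicts Weiss' bound \cite{WeissS} on the Gromoll filtration of such spheres.

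The theorem is also false for $d\leq3$, where $\Top(d)\simeq\OO(d)$. We do not settle the case $d=4$, in which our links would have codimension two. Nor do we show that the sections at different primes come from one section over $\bZ[\frac12]$.

\section{Localisation at large elementary abelian groups}

From now on $p$ is an odd prime, and cohomology has $\bF_p$-coefficients unless stated otherwise. Limits, colimits, fibres and lifts are meant in the homotopical sense.

A space is \emph{$p$-finite} if it has finitely many components, each having finitely many non-zero homotopy groups, all of which are finite $p$-groups. By definition $Z^\wedge_p$ is the limit of all $p$-finite spaces under $Z$. Maps into it extend uniquely along mod $p$ homology equivalences. The set $[Y,Z^\wedge_p]$ is naturally compact Hausdorff, and is the inverse limit of the corresponding sets for the finite subcomplexes of $Y$ \cite[\S3]{Sullivan}. Hence, given $Z\to Z'$, a map $Y\to(Z')^\wedge_p$ lifts to $Z^\wedge_p$ if it does so on every finite subcomplex. We refer to this as \emph{compactness}.

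\subsection{Local equivalences}
Let $\Gamma=\Gamma_N=(C_p)^N$. Let $\chi_1,\ldots,\chi_N$ be its coordinate characters and $c_i\in H^2(B\Gamma)$ their Chern classes. Let $U$ be the multiplicative set of non-zero homogeneous elements of $\bF_p[c_1,c_2,\ldots]$. To a sequence of spaces $Y=(Y_N\to B\Gamma_N)$, given for all large $N$, we associate the $E_\infty$-algebra
$$\cC(Y)=U^{-1}\colim_{M}\prod_{N\geq M}C^*(Y_N;\bF_p).$$
Its cohomology is
$$h^*(Y)=U^{-1}\Big(\prod_NH^*(Y_N)\Big/\bigoplus_NH^*(Y_N)\Big),$$
the product being formed in each degree. A map of sequences is a \emph{local equivalence} if it induces an isomorphism on $h^*$.

\begin{lemma}\label{lem:basic}\mbox{}
\begin{enumerate}[(i)]
\item For any space $X$, the map $H^*(X)[c_1,c_2,\ldots]\to h^*(X\times B\Gamma)$ is injective.
\item If $X$ is a finite connected complex, then $Y\to X\times B\Gamma$ is a local equivalence provided that its pullback to one point of $X$ is.
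\end{enumerate}
\end{lemma}
\begin{proof}
The first part holds because $H^*(X\times B\Gamma_N)$ is free over $\bF_p[c_1,\ldots,c_N]$. The second follows by induction over cells, as $\cC$ takes pushouts to pullbacks.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $X$ be a finite complex and $Y\to X\times B\Gamma$ a local equivalence. Let $Z\to Z'$ and $x\colon X\to(Z')^\wedge_p$ be maps. If the pullback of $x$ to each $Y_N$ lifts to $Z^\wedge_p$, then $x$ lifts to $Z^\wedge_p$.
\end{lemma}
\begin{proof}
Put $E=\cC(B\Gamma)$. This is non-zero by Lemma \ref{lem:basic}(i), and as $X$ is finite we have $\cC(Y)\simeq\cC(X\times B\Gamma)\simeq E^X$. For $p$-finite $F$, let $F(E)$ be the space of maps of $E_\infty$-$\bF_p$-algebras $C^*(F)\to E$.

Cochains take pullbacks of $p$-finite spaces to pushouts, by convergence of the Eilenberg--Moore spectral sequence \cite{Dwyer}. So $F\mapsto F(E)$ preserves finite limits, and hence has the form $\colim_\alpha\Map(\Pi_\alpha,F)$ for a cofiltered system of $p$-finite spaces $\Pi_\alpha$. Since $E\neq0$ we have $\emptyset(E)=\emptyset$, so no $\Pi_\alpha$ is empty. A cofiltered limit of non-empty $p$-finite spaces is non-empty (see \cite[\S3]{Sullivan}, \cite[\S3]{Lurie}), and a point of $\lim\Pi_\alpha$ gives a natural map $F(E)\to F$. Its composite with the evident map $F\to F(E)$ is the identity by the Yoneda lemma, as $F=\Map(*,F)$.

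It follows that
$$\prod_N\Map(Y_N,F)\lra\Map_{E_\infty}(C^*(F),\cC(Y))\simeq\Map(X,F(E))\lra\Map(X,F)$$
is a left inverse to pullback, naturally in $F$. Taking limits gives left inverses for the targets $Z^\wedge_p$ and $(Z')^\wedge_p$, compatible with the map between them. Apply the first of these to the given lifts.
\end{proof}

\subsection{Cubes}
Our local equivalences will come from diagrams of the following kind.

\begin{definition}
Let $S\mapsto X(S)$ be a contravariant functor from subsets of $\Gamma$ to spaces, equivariant for the translation action of $\Gamma$. We call it an \emph{admissible cube} if for every $S\neq\emptyset$ the map $X(S)\to\lim_{S'\subsetneq S}X(S')$ is $\max(1,|S|-2)$-connected.
\end{definition}

This condition can be checked on the fibres over $X(\emptyset)$. It is preserved by sequential colimits, and by restriction to an invariant component of $X(\emptyset)$. It implies that $X(\Gamma)\to X(\emptyset)$ is 1-connected, this being a composite of base changes of the maps in the definition.

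\begin{lemma}\label{lem:cube}
Given an admissible cube for each large $N$, the maps $X(\Gamma)_{h\Gamma}\to X(\emptyset)_{h\Gamma}$ form a local equivalence.
\end{lemma}
\begin{proof}
Put $k(S)=\max(1,|S|-2)$, which is monotone and at least $|S|/3$. By the dual Blakers--Massey theorem \cite[Theorem 2.6]{Goodwillie}, the face $\{X(S')\}_{S'\subset S}$ is $k$-cocartesian, where $k$ is the minimum of $|S|-1+\sum_\alpha k(S_\alpha)$ over partitions of $S$ into non-empty sets $S_\alpha$. The total cofibre $D(S)$ of the cube of cochain complexes $\{C^*X(S')\}_{S'\subset S}$ therefore has cohomology only in degrees at least $k+1-|S|\geq|S|/3$.

Consider the equivariant filtration $F_r=\colim_{|S|\leq r}C^*X(S)$. It runs from $F_0=C^*X(\emptyset)$ to $F_\infty=C^*X(\Gamma)$, and $F_r/F_{r-1}=\bigoplus_{|S|=r}D(S)$. Fix $n$. As $F_\infty/F_{3n}$ has cohomology only in degrees $>n$, the map
$$H^n(\Gamma;F_{3n}/F_0)\lra H^n(\Gamma;F_\infty/F_0)$$
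is onto. By Shapiro's lemma $H^*(\Gamma;F_r/F_{r-1})$ is a sum of groups $H^*(\Gamma_S;D(S))$, where $\Gamma_S$ is the stabiliser of an $r$-element set $S$. If $r\geq1$ then $|\Gamma_S|\leq r$, because $\Gamma_S$ acts freely on $S$.

Choose $m$ with $p^m>3n$, and let $u\in U$ be the product of all non-zero linear forms in $c_1,\ldots,c_m$. For $N\geq m$, a subgroup of $\Gamma_N$ of order at most $3n$ does not surject onto $\Gamma_m$, so $u$ restricts to zero on it. Thus $u^{3n}$ annihilates $H^*(\Gamma;F_{3n}/F_0)$, and hence $H^n(\Gamma;F_\infty/F_0)$, for all $N\geq m$. Since $u$ does not depend on $N$, the relative groups vanish in $h^*$.
\end{proof}

\subsection{The main construction}
The geometric work goes into the following statement.

\begin{proposition}\label{prop:main}
There are a connected space $\cB$ and a map $\sigma\colon\cB\to G/\Top[\frac12]$ with the following properties.
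\begin{enumerate}[(i)]
\item The map $\sigma$ is a mod $p$ homology equivalence followed by a map which has a section.
\item For each finite connected complex $X\to\cB$ there is a local equivalence $\widetilde Y\to X\times B\Gamma$ such that every composite $\widetilde Y_N\to X\to\cB\to(G/\Top)^\wedge_p$ lifts to $(G/\Top(5))^\wedge_p$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem \ref{thm:section} and its corollaries, assuming Proposition \ref{prop:main}}
It is enough to treat $d=5$. By (ii), Lemma \ref{lem:descent} and compactness, $\cB\to(G/\Top)^\wedge_p$ lifts to $(G/\Top(5))^\wedge_p$. Extend this lift along the homology equivalence in (i) and precompose with the section there. The result is a lift of the completion map $G/\Top[\frac12]\to(G/\Top)^\wedge_p$. That map is a mod $p$ homology equivalence, so the lift extends to a section. \qed

\begin{proof}[Proof of Corollary \ref{cor:BTop}]
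Over $G/\Top$, the ratio of $\Delta$ to the trivial Thom class is a unit $s$ in $KO[\frac12]$-theory. This unit defines Sullivan's equivalence, and $\wp_i=p_i(s)$. The class $\psi^2(\Delta)/\Delta$ restricts to $\psi^2(s)/s$, and the corresponding self-map of $B\SO[\frac12]$ multiplies $\pi_{4i}$ by $4^i-1$. So $q_i$ restricts to $(4^i-1)\wp_i$ modulo decomposables. The classes in question thus restrict to part of a set of polynomial generators of $H^*(G/\Top)$, and Corollary \ref{cor:indep} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unstable}]
We may take $d=6$, so that all spaces involved have finite type. By McGibbon \cite{McGibbon}, the space of pointed maps from a connected infinite loop space with torsion fundamental group to $(S^5)^\wedge_p$ is contractible. Applying this to $\mathrm{Spin}$ and using the fibration $\Omega^5_1S^5\to SG(6)\to S^5$ gives $\Map_*(\mathrm{Spin},SG(6)^\wedge_p)\simeq*$. By the bar filtration, every map from $(G/\Top)^\wedge_p\simeq B\mathrm{Spin}^\wedge_p$ to $BSG(6)^\wedge_p$ is then null.

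The map $(G/\Top)^\wedge_p\to B\STop(6)^\wedge_p$ provided by Theorem \ref{thm:section} therefore lifts to $(G(6)/\Top(6))^\wedge_p$. Stabilising the lift gives a self-map of $(G/\Top)^\wedge_p$ over $B\STop^\wedge_p$. It is an equivalence, because the homotopy groups of the first space inject into those of the second.
\end{proof}

\section{Signatures of families of 5-manifolds}

Here we define $\sigma$, and reduce Proposition \ref{prop:main} to a statement about realising linking forms.

\subsection{Normal maps and linking forms}\label{sec:normal}
Let $M$ be $T^5$ or $S^5$; the sphere is needed only in Section \ref{sec:Euler}. Put $R=\bZ[\pi_1M]$, with the involution $\bar\gamma=\gamma^{-1}$, and let $Q$ be its field of fractions. By a \emph{normal map} we shall mean
\begin{enumerate}[(i)]
\item a closed connected oriented topological 5-manifold $P$ which admits a smooth structure,
\item a degree one map $f\colon P\to M$ which is an isomorphism on $\pi_1$, and for which $K(P):=H_2(\widetilde P;\bZ)$ is a torsion $R$-module,
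\item a stable oriented topological bundle $\xi$ on $M$, and a stable oriented isomorphism $b\colon TP\cong f^*\xi$.
\end{enumerate}
As $f^*$ is injective, smoothability is the vanishing of the Kirby--Siebenmann class of $\xi$, so it is unaffected by surgery. By duality $H_3(\widetilde P;\bZ)=\mathrm{Hom}_R(K(P),R)=0$. If $M=T^5$ then $K(P)$ is the only reduced homology of $\widetilde P$.

Let $x$ and $y$ be 2-cycles in $\widetilde P$ with disjoint images in $P$. Choose $0\neq r\in R$ and a chain $w$ with $\partial w=rx$, and put
$$\Lk(x,y)=r^{-1}\sum_{\gamma\in\pi_1M}(w\cdot\gamma y)\,\gamma\in Q.$$
This is well defined since $H_3(\widetilde P;\bZ)=0$, and it is skew-hermitian. It reduces to the linking form $\lk\colon K(P)\times K(P)\to Q/R$.

For the rest of this section let $M=T^5$. Let $\cN$ be the moduli space of normal maps, that is, the disjoint union over homeomorphism types of the homotopy orbits of $\mathrm{Homeo}^+(P)$ acting on the space of triples $(f,\xi,b)$. Let $\cF$ be the groupoid of torsion $R$-modules with a skew-hermitian $Q/R$-valued form. The linking form defines a map $K\colon\cN\to\cF$.

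Pullback along the covering $2\colon T^5\to T^5$ defines a transfer $\tau\colon\cN\to\cN$. There is a matching transfer $\tau\colon\cF\to\cF$. It restricts scalars along the map $\rho\colon R\to R$ given by $\gamma\mapsto\gamma^2$, and composes the form with the projection of $Q=\bigoplus_{\gamma\in\{0,1\}^5}\gamma\cdot\rho(Q)$ to the summand $\rho(Q)\cong Q$. We have $K\tau=\tau K$.

\subsection{Recollections on $L$-theory}
Write $\bL_n(R)=\Omega^{\infty+n}L(R)[\frac12]$. With 2 inverted there is no difference between decorations, between quadratic and symmetric $L$-theory, or between integral and rational group rings (see \cite[\S22]{Ranicki}). A family of $n$-dimensional algebraic Poincar\'e complexes over a space $Y$ determines a map $Y\to\bL_n(R)$. This construction is additive, and gives a null map if there is a family of Lagrangians. We use the following facts from surgery theory \cite[\S\S15--18, 24]{Ranicki}.
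\begin{enumerate}[(a)]
\item The identity component of $\bL_0(\bZ)$ is $G/\Top[\frac12]$.
\item Poincar\'e duality and assembly give an equivalence
$$\alpha\colon\Map(T^n,\bL_0(\bZ))\lra\bL_n(\bZ[\bZ^n]).$$
It takes pullback along a finite covering to the transfer, and pullback along the projection $T^5\to T^4$ to product with the circle.
\item The map $\alpha$ takes the normal invariant of a family of degree one normal maps to the class of its family of kernel complexes.
\end{enumerate}
We choose the sign convention for normal invariants in which their underlying bundle is $\xi$. Let $\nu\colon\cN\to G/\Top$ be the value of the normal invariant at $0\in T^5$.

Put $R'=\bZ[\bZ^4]$, so that $R=R'[z^{\pm1}]$. Let $\cB$ be the colimit over $g$ of the classifying spaces of the automorphism groups of the hyperbolic quadratic forms of rank $2g$ over $R'$. Regarding a form as a 4-dimensional Poincar\'e complex gives a map
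$$\sigma_0\colon\cB\lra\bL_4(R')\xrightarrow{\alpha^{-1}}\Map(T^4,\bL_0(\bZ))\xrightarrow{\mathrm{ev}_0}\bL_0(\bZ),$$
which lands in $G/\Top[\frac12]$. We set $\sigma=\pm4\sigma_0$, with the sign fixed in Lemma \ref{lem:invariant} below.

\begin{proof}[Proof of Proposition \ref{prop:main}(i)]
The plus construction $\cB^+$ is the identity component of the Grothendieck--Witt space of quadratic forms over $R'$. By \cite{HS} this is the infinite loop space of a Grothendieck--Witt spectrum in the sense of \cite{CDH}. By the main theorem of \cite{CDH}, the map from such a spectrum to its $L$-spectrum has a section after inverting 2. Hence $\cB^+[\frac12]$ maps to the identity component of $\bL_4(R')$ by a map with a section. The map $\mathrm{ev}_0$ has a section too, and multiplication by $\pm4$ is an equivalence.
\end{proof}

\subsection{A free form of signature four}

\begin{lemma}\label{lem:form}
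There is a $\Gamma$-invariant unimodular symmetric $\bZ$-valued form $A$ on a finitely generated free $\bZ[\Gamma]$-module, such that $A\otimes\bQ$ is the sum of $\langle1\rangle^4$ with trivial action and a form with an invariant Lagrangian.
\end{lemma}
\begin{proof}
Solve $a^2+b^2\equiv-1$ modulo $|\Gamma|$. The matrix $\left(\begin{smallmatrix}a&-b\\b&a\end{smallmatrix}\right)$ has determinant $-1$ modulo $|\Gamma|$, so it is the reduction of some $C\in\mathrm{GL}_2(\bZ)$. Then $D=C^TC$ and its inverse are both congruent to $-I$. Put $\varepsilon=|\Gamma|^{-1}\sum_{g\in\Gamma}g$. The hermitian matrices
$$\varepsilon D-(1-\varepsilon)I\qquad\text{and}\qquad\varepsilon D^{-1}-(1-\varepsilon)I$$
have entries in $\bZ[\Gamma]$ and are mutually inverse. Take the block sum of the first with $I$, and let $A$ be the coefficient of $1\in\Gamma$ in the resulting form on $\bZ[\Gamma]^4$.

Rationally, on the image of $1-\varepsilon$ this is $(-I)\oplus I$, which has the diagonal as a Lagrangian. On the image of $\varepsilon$ it is $\langle|\Gamma|^{-1}\rangle^4$, which is isomorphic to $\langle1\rangle^4$ by the four squares theorem.
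\end{proof}

\subsection{Realising linking forms}
A unimodular hermitian form $\Lambda$ over $R'$ gives a linking form $\kappa(\Lambda)\in\cF$: let $z$ act on $\Lambda$ as the identity, and use the pairing $\langle x,y\rangle/(z-1)$.

A finite connected complex $X\to\cB$ carries a local system $\Lambda$ of hermitian forms with hyperbolic fibres. Let $Y_{N,k}$ be the pullback of $K\colon\cN\to\cF$ along
$$\tau^k\kappa(\Lambda\otimes A)\colon X\times B\Gamma_N\lra\cF,$$
and let $Y_N=\colim_kY_{N,k}$, the colimit being formed along $\tau$.

\begin{lemma}\label{lem:invariant}
For a suitable universal sign in the definition of $\sigma$, the map $\nu\colon Y_{N,k}\to G/\Top[\frac12]$ is homotopic to $Y_{N,k}\to X\to\cB\xrightarrow{\sigma}G/\Top[\frac12]$.
\end{lemma}
\begin{proof}
Consider a 5-dimensional Poincar\'e complex over $R\otimes\bQ$ whose homology is a torsion module $K$ in degree 2. By duality $K$ has projective dimension at most 1. The $i$th homotopy group of the space of symmetric structures on the complex is a summand of $\mathrm{Tor}_{i+1}(K,K)$. This space is therefore discrete, and it is the set of linking forms on $K$ (see \cite[\S3.4]{RanickiE}). So a family of such complexes is determined by its local system of linking forms.

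The circle has chain complex $z-1\colon\bZ[z^{\pm1}]\to\bZ[z^{\pm1}]$ and linking form $\pm1/(z-1)$. Hence the family of kernel complexes over $Y_{N,k}$ is rationally, up to this sign, the $k$-fold transfer of the product of $\Lambda\otimes A$ with the circle. By (b) and (c), $\pm\nu$ is obtained by applying $\mathrm{ev}_0\circ\alpha^{-1}$ to the class of $\Lambda\otimes A$ in $\bL_4(R')$. By Lemma \ref{lem:form} this class is four times that of $\Lambda$.
\end{proof}

\begin{proposition}\label{prop:realise}
The maps $Y_N\to X\times B\Gamma_N$ form a local equivalence.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:main}(ii), assuming Proposition \ref{prop:realise}}
Let $\widetilde Y_{N,k}\to Y_{N,k}$ be the bundle with fibres $\widetilde P=P\times_{T^5}\bR^5$. The transfer does not change these fibres, so in the colimit we obtain a fibration $\widetilde Y_N\to Y_N$. The reduced homology of its fibres is $\Lambda\otimes A$, in degree 2, and therefore
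$$H^*(Y_N,\widetilde Y_N)=H^{*-3}(Y_N;\mathrm{Hom}(\Lambda\otimes A,\bF_p)).$$
As $A$ is free over $\bZ[\Gamma]$, the right-hand side is the cohomology of the $\Gamma$-cover of $Y_N$ with local coefficients, so $c_1$ annihilates it. Thus $\widetilde Y\to Y$ is a local equivalence, and hence so is $\widetilde Y\to X\times B\Gamma$.

The vertical tangent bundle of $\widetilde Y_{N,k}\to Y_{N,k}$ has rank 5. Using $b$ and the contraction of $\bR^5$, it is stably the pullback of the fibre of $\xi$ at $0$, which is the bundle underlying $\nu$. So the pullback of $\nu$ to $\widetilde Y_{N,k}$ lifts to $G/\Top(5)=G/\Top\times_{B\Top}B\Top(5)$. Lemma \ref{lem:invariant} and compactness now give the required lift on $\widetilde Y_N$. \qed

\section{Construction of bundles}

It remains to prove Proposition \ref{prop:realise}. We first study spaces of 2-dimensional links in a 5-manifold, and then apply the result at both ends of a surgery.

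\subsection{Handles}
Fix a normal map $P\to M$ as in Section \ref{sec:normal}. A \emph{handle} on it consists of an orientation-preserving embedding $\phi\colon S^2\times\bR^3\to P$, a lift of $\phi$ to $\widetilde P$, and an extension of $(f,b)$ over the trace of the surgery on $\phi$. A handle has a class in $K(P)$. It also has a self-linking number in $Q$, obtained by applying $\Lk$ to the lifted core and a parallel copy.

We shall use results about smooth embeddings, which is justified as follows. Choose a smooth structure on $P$, let $H$ be a disjoint union of copies of $S^2\times\bR^3$, and write $\Bun$ for spaces of maps of tangent bundles. By smoothing theory \cite[Essay V]{KS}, \cite{Lashof}, we have
$$\Emb^{\mathrm{Diff}}(H,P)\simeq\Emb^{\Top}(H,P)\times_{\Bun^{\Top}(H,P)}\Bun^{\OO}(H,P).$$
The map $\Bun^{\OO}\to\Bun^{\Top}$ is onto on $\pi_0$, since $\Top(5)/\OO(5)$ is 2-connected, and both functors take disjoint unions to products. So the fibres of $\Emb\to\Bun$ may be computed smoothly. The same holds for the total fibres of the cubes of dimension at least 2 obtained by forgetting components of $H$.

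\begin{lemma}\label{lem:handle}
Let $a\in K(P)$, and let $s\in Q$ be a lift of $\lk(a,a)$ with $\bar s=-s$. The space of handles with class $a$ and self-linking number $s$ has one or two path components. The group $\pi_3(\Top)$ acts transitively on them by altering the extension of $b$.
\end{lemma}
\begin{proof}
Define formal handles by allowing $\phi$ to be any orientation-preserving map of tangent bundles. As $\Top/\Top(5)$ is 4-connected, the set of components of the space of formal handles is $\pi_3(\widetilde M,\widetilde P)=K(P)$.

By the discussion above and Smale--Hirsch theory, a fibre of the map from handles to formal handles is a fibre of $\Emb(S^2,P)\to\mathrm{Imm}(S^2,P)$. It is non-empty by general position. Since $2\cdot5>3(2+1)$, counting the double points of regular homotopies makes its set of components a torsor for $R/\{x+\bar x\}$ \cite{Dax,HQ}. The action of $\mu$ changes the self-linking number by $\pm(\mu-\bar\mu)$. As $\pi_1M$ has no 2-torsion, $\mu\mapsto\mu-\bar\mu$ maps $R/\{x+\bar x\}$ onto the skew elements of $R$, with kernel $\{0,1\}$. This proves the first claim.

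The element $\mu=1$ is realised by a regular homotopy supported in a small ball. This changes the embedded sphere by connected sum with a smooth 2-sphere in $S^5$, which is unknotted. As $\pi_2\SO(3)=0$, the lifted embeddings $\phi$ before and after are isotopic. The extension of $f$ is unique up to homotopy, because $\pi_3(M)=0$. So the two handles differ only in the extension of $b$.
\end{proof}

\subsection{Links}
A \emph{link} is a collection of handles with disjoint images in $P$. Let $B$ be a finite set, let $(a_i)_{i\in B}$ be elements of $K(P)$, and let $\ell$ be a skew-hermitian matrix over $Q$ lifting $(\lk(a_i,a_j))$. For each $i$ choose one of the components of Lemma \ref{lem:handle} for the pair $(a_i,\ell_{ii})$. For $S\subset B$, let $L(S)$ be the space of links indexed by $S$ whose handles lie in the chosen components and whose linking matrix is $\ell|_S$.

\begin{lemma}\label{lem:link}
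For disjoint non-empty subsets $S_1,\ldots,S_r\subset B$, with $r\geq1$, the $r$-cube $J\mapsto L(\bigcup_{j\in J}S_j)$ is $\max(1,r-2)$-cartesian.
\end{lemma}
\begin{proof}
By \cite[Theorem B]{GK}, the cube of spaces of disjoint embeddings of $r\geq2$ manifolds of handle dimensions $q_j$ in a 5-manifold is $(3-5+\sum_j(5-q_j-2))$-cartesian. Here $q_j=2$, so this number is $r-2$. Our additional data and conditions involve at most two handles at a time. For $r\geq3$, the map from the initial vertex of our cube to the limit of the rest is therefore a base change of the corresponding map for embeddings. This settles the case $r\geq3$.

The space $L(\{i\})$ is connected by definition. We claim that $L(\{i,j\})\to L(\{i\})\times L(\{j\})$ has connected fibres. If we drop the condition on the linking number, such a fibre is a fibre of $\Emb(S^2,P\setminus\Sigma)\to\Emb(S^2,P)$, where $\Sigma$ is the core of the $i$th handle. The square comparing this map with $\Map(S^2,P\setminus\Sigma)\to\Map(S^2,P)$ is 1-cartesian \cite[Theorem E]{GK}, so the fibres of the two maps have the same components. The pair $(P,P\setminus\Sigma)$ is 2-connected, and its third homotopy group is the free $R$-module on a meridian disc. By obstruction theory the set of components is thus a torsor for $R$, and acting by an element of $R$ adds it to the linking number with $\Sigma$. Exactly one component has the prescribed linking number, which proves the claim.

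We now know that $L(S)\to\lim_{S'\subsetneq S}L(S')$ is 1-connected for every $S\neq\emptyset$. The maps $L(S_1)\to*$ and $L(S_1\cup S_2)\to L(S_1)\times L(S_2)$ are composites of base changes of these maps, as one sees by adjoining the missing subsets in order of size. So they are 1-connected too.
\end{proof}

\subsection{Surgery}
Let $M=T^5$, and let $\cS\subset\cN$ consist of the normal maps with $K(P)=0$. For these $f$ is a homotopy equivalence, and the space of pairs $(\xi,b)$ is contractible.

Suppose that $\ell$ is an invertible skew-hermitian $B\times B$ matrix over $Q$, and that $\lambda=\ell^{-1}$ has entries in $R$. Write $K_\ell$ for the module $R^B/R^B\lambda$, with generators $a_i$ and with the linking form given on these by $\ell$.

\begin{lemma}\label{lem:surgery}
For a universal sign $\pm$, surgery gives an equivalence between
\begin{enumerate}[(i)]
\item the space of $P\in\cN$ with an isometry $K_\ell\cong K(P)$ and a link having classes $a_i$ and linking matrix $\ell$, and
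\item the space of $P_0\in\cS$ with a link having linking matrix $\pm\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Surgery on a link produces a manifold containing the dual link, formed by the belt spheres, and surgery on the dual link returns the original. This works in families, as the two links describe the same trace from its two ends. So we need only match the homological conditions.

Starting from (i), let $C$ be the exterior of the link. There is an exact sequence
$$0\lra R^B\lra H_2(\widetilde C;\bZ)\lra K_\ell\lra0$$
whose first term is generated by the meridians. Linking with the cores gives a map $H_2(\widetilde C;\bZ)\to Q^B$, which takes the meridians to the standard basis and the longitudes to the rows of $\ell$. The induced map $K_\ell\to Q^B/R^B$ is $x\mapsto x\ell$, which is injective. Hence $H_2(\widetilde C;\bZ)\cong R^B+R^B\ell=R^B\ell$. This module is free on the longitudes, and $\lambda$ expresses the meridians in terms of them. Surgery kills the longitudes, and exchanges longitudes with meridians up to sign. So the result is as in (ii).

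Starting from (ii), $H_2(\widetilde C;\bZ)$ is free on the meridians, and $\pm\lambda$ expresses the longitudes in terms of them. The same exchange shows that the surgered manifold has kernel $R^B/R^B\lambda$, generated by the dual link, and that the dual link has linking matrix $\ell$.
\end{proof}

\begin{lemma}\label{lem:torus}
The space $\cS$ is connected, and $\colim(\cS\xrightarrow{\tau}\cS\xrightarrow{\tau}\cdots)$ is contractible.
\end{lemma}
\begin{proof}
Connectedness is the topological rigidity of $T^5$ \cite[Essay V, Appendix C]{KS}. The loop space of $\cS$ at the identity map is the group of homeomorphisms $h$ of $\bR^5$ which commute with integer translations, and $\tau$ sends $h$ to $x\mapsto\frac12h(2x)$. A compact family of such homeomorphisms has bounded displacement, so iterating $\tau$ moves it into any given neighbourhood of the identity. It then becomes null, because $\mathrm{Homeo}(T^5)$ is locally contractible \cite{EK}.
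\end{proof}

\subsection{Proof of Proposition \ref{prop:realise}}
By Lemma \ref{lem:basic}(ii) we may take $X$ to be a point, so that $\Lambda$ has a hyperbolic basis $(e_j,f_j)$. Let $\Phi_k$ be the space of $P\in\cN$ with an isometry $\tau^k\kappa(\Lambda\otimes A)\cong K(P)$. Using the subscript $\infty$ for colimits along $\tau$, we have $Y_N=(\Phi_\infty)_{h\Gamma}$.

\emph{Step 1: presentations.} Choose a $\bZ$-basis $(v_i)$ of $A$ which is permuted freely by $\Gamma$, and let $(v_i^*)$ be the dual basis. Then $B_0=\{e_j\otimes v_i,f_j\otimes v_i^*\}$ is a hyperbolic basis of $\Lambda\otimes A$, again permuted freely. It identifies $\kappa(\Lambda\otimes A)$ equivariantly with $K_{\ell_0}$, where $\ell_0$ is a block sum of copies of
$$\begin{pmatrix}0&z/(z-1)\\1/(z-1)&0\end{pmatrix}=\begin{pmatrix}0&z-1\\1-z^{-1}&0\end{pmatrix}^{-1}.$$
Using the coset representatives $\{0,1\}^5$, restriction of scalars gives invariant matrices $\ell_k$, indexed by the free $\Gamma$-sets $B_k=B_{k-1}\times\{0,1\}^5$, with $\tau^k\kappa(\Lambda\otimes A)=K_{\ell_k}$. The transfer takes a link with matrix $\ell_k$ to one with matrix $\ell_{k+1}$. The element $z$ acts trivially on every $K_{\ell_k}$.

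\emph{Step 2: two cubes.} Let $\cE_k$ be the space of Lemma \ref{lem:surgery} for the matrix $\ell_k$. Its two descriptions give equivariant maps
$$\cS\longleftarrow\cS_k'\longleftarrow\cE_k\lra\Phi_k'\lra\Phi_k,$$
compatible with $\tau$. Here $\cS'_k$ and $\Phi'_k$ are the covering spaces which record, for each $i\in B_k$, a choice of component as in Lemma \ref{lem:handle}.

Write $B_0=\Gamma\times B'$, so that every $B_k$ maps equivariantly to $\Gamma$. For $S\subset\Gamma$, consider links indexed by the preimage of $S$ in $B_k$. By Lemma \ref{lem:link}, this exhibits each of $\cE_k\to\cS'_k$ and $\cE_k\to\Phi'_k$ as the map $X(\Gamma)\to X(\emptyset)$ of an admissible cube. The same then holds for $k=\infty$. In particular both maps are bijective on $\pi_0$.

Making the same choice for all labels in each $\Gamma$-orbit gives an invariant component of $\cS'_0$. It determines invariant components $\cS_k''\subset\cS'_k$, $\cE''_k\subset\cE_k$ and $\Phi_k''\subset\Phi'_k$ for all $k$. By Lemma \ref{lem:torus}, $\cS''_\infty$ is a connected covering of a contractible space, so it is contractible. Two applications of Lemma \ref{lem:cube} give
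\begin{equation}\label{eq:zigzag}
h^*(B\Gamma)\cong h^*((\cE''_\infty)_{h\Gamma})\cong h^*((\Phi''_\infty)_{h\Gamma}).
\end{equation}

\emph{Step 3: the map $\Phi_k\to\Phi_{k+1}$ lands in one component.} Put $\Pi=\pi_3(\Top)$. The group $\Pi^{B_k}$ acts on $\pi_0\cE_k=\pi_0\cS'_k$ by altering the extension of $b$ over the handles attached to $P_0$. By Lemmas \ref{lem:handle} and \ref{lem:torus} this action is transitive, and $2\Pi^{B_k}$ acts trivially. The map $\pi_0\cE_k\to\pi_0\Phi_k$ is onto.

Let $W$ be the trace from $P_0$ to $P$. An element $w\in\Pi^{B_k}=H^3(W,P_0;\Pi)$ does not change $P$, $f$, $\xi$ or the isometry. It changes $b$ by a map from $P$ to the 2-connected cover of $\Top$. Since $\pi_4(\Top)=\pi_5(\Top)=0$, this map is determined by the image of $w$ in $H^3(P;\Pi)$, which is Poincar\'e dual to
$$\sum_{i\in B_k}w_i\cdot[\text{$i$th belt sphere}]\in H_2(P;\Pi).$$
The transfer replaces $w$ by the element $\tau w$ which has the value $w_i$ on each of the 32 lifts of the $i$th handle. These lifts fall into pairs differing by $z$. The two belt spheres in a pair are homologous, because $z$ acts trivially on $K_{\ell_k}$. So $\tau w$ has the same effect on $b$ as an element of $2\Pi^{B_{k+1}}$, and hence does not change the component of $\Phi_{k+1}$.

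\emph{Step 4: conclusion.} Let $\Phi^0_k$ be the component of $\Phi_k$ covered by $\Phi''_k$. By Step 3 we have $\Phi_\infty=\colim\Phi_k^0$. The covering $\Phi'_k\to\Phi_k$ is a fibre product of coverings of degree at most 2, so the degree of $\Phi''_k\to\Phi^0_k$ is a power of 2. As $p$ is odd, $(\Phi''_k)_{h\Gamma}\to(\Phi_k^0)_{h\Gamma}$ is onto in mod $p$ homology, and this persists in the colimit. The second map in
$$h^*(B\Gamma)\lra h^*((\Phi_\infty)_{h\Gamma})\lra h^*((\Phi''_\infty)_{h\Gamma})$$
is therefore injective. The composite is an isomorphism by \eqref{eq:zigzag}, so the first map is one too. \qed

\section{The Euler class}\label{sec:Euler}

We finish with the proof of Theorem \ref{thm:Euler}. It follows the construction of \cite{GRW}, with a space of links taking the place of a single invariant link.

First let $2n=6$. By work of Bak and Wall, for a group of odd order every virtual character of the form $4(\chi-\bar\chi)$ is the multisignature of a unimodular skew-hermitian form on a free module over the group ring (see \cite[\S10]{HT}). For $N\geq m$ we may thus choose a finite free $\Gamma$-set $B$ and an invariant unimodular skew-symmetric $B\times B$ integer matrix $\ell$ with multisignature $4\sum_{j=1}^m(\chi_j-\bar\chi_j)$.

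Let $V$ be the universal bundle over $B\SO(6)$. The identity of $S(V)$, with $\xi=V$, is a family of normal maps to 5-spheres. Since $B\SO(6)$ is simply connected, we can continuously choose a component as in Lemma \ref{lem:handle} for the pair $(0,0)$, and we use it for every $i\in B$. By Lemma \ref{lem:link}, the fibrewise spaces of links with matrix $\ell$ form an admissible cube with $X(\emptyset)=B\SO(6)$. Put $Y_N=X(\Gamma)_{h\Gamma}$. By Lemmas \ref{lem:cube} and \ref{lem:basic}(i), the map
\begin{equation}\label{eq:inj}
H^*(B\SO(6))[c_1,\ldots,c_m]\lra h^*(Y)
\end{equation}
is injective.

Over $Y_N$, attach the handles to the disc bundle $D(V)$. We get a bundle $W$ of 6-manifolds with intersection form $\pm\ell$, whose vertical tangent bundle is stably the pullback of $V$. As $\ell$ is unimodular, the fibres of $\partial W$ are homeomorphic to $S^5$, and $\partial W\to S(V)$ is a fibre homotopy equivalence. Let $\widehat W$ be obtained by coning off $\partial W$ fibrewise, and let $V'$ be its vertical tangent bundle along the cone points. This is an oriented $\bR^6$-bundle over $Y_N$ with $e(V')=\pm e(V)$.

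The class $\cL_i(T\widehat W)-\cL_i(V)$ vanishes on $W$, so it is the product of the Thom class of $V'$ with some $y_i\in H^{4i-6}(Y_N)$. Restricting to the cone points gives
$$\cL_i(V')=\cL_i(V)+e(V')\,y_i,$$
while integrating along the fibres gives $y_i=\int\cL_i(T\widehat W)$. We have $y_1=0$. For $i\geq2$, the family signature theorem with $\bZ[\frac1{(2i+1)!}]$-coefficients (\cite{RW}, see \cite[Section 3.1]{GRW}) identifies this integral with $2^{2i-3}\mathrm{ch}_{2i-3}$ of the multisignature, so
$$y_i=\pm\frac{2^{2i}}{(2i-3)!}\sum_{j=1}^mc_j^{2i-3}\qquad(2\leq i\leq m).$$
The exponents are prime to $p$, so these power sums are algebraically independent over $H^*(B\SO(6))$ by the Jacobian criterion. The classes $e(V)$ and, if $m\geq1$, $\cL_1(V)$ are algebraically independent in the domain $H^*(B\SO(6))$. It follows from \eqref{eq:inj} that $e(V'),\cL_1(V'),\ldots,\cL_m(V')$ are algebraically independent in $h^*(Y)$. The universal classes are therefore algebraically independent too.

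For $2n>6$, add to the universal $\bR^6$-bundle $n-3$ universal oriented plane bundles, with Euler classes $x_1,\ldots,x_{n-3}$. This multiplies $e$ by $\prod_jx_j$ and the total class $\cL$ by $\prod_jx_j/\tanh(x_j)$. Over the field $\bF_p(x_1,\ldots,x_{n-3})$ this is an invertible affine change of the variables $e,\cL_1,\ldots,\cL_m$, so they remain algebraically independent. \qed

\end{document}
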